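# Asymptotic equivalence of Markov chains and Gaussian white noise, with the sharp smoothness threshold in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We observe $n$ steps of a Markov chain on $[0,1]^d$ whose unknown transition density is bounded below and lies in an anisotropic Hölder ball. We construct an explicit variance-stabilizing transformation of transition densities. The chain is globally asymptotically equivalent, in Le Cam's sense, to the resulting Gaussian white noise model if and only if the harmonic mean of the smoothness indices exceeds $d$. Above this threshold it is also equivalent to an experiment with conditionally independent observations. We determine the Le Cam distance to the Gaussian model up to logarithmic factors. The same proof extends Nussbaum's equivalence theorem for density estimation to every dimension $D$, at the expected sharp threshold $D/2$.

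## 1. Introduction

### 1.1 Previous results

Clémençon (2000) and Lacour (2007) estimate a transition density through an analogy with regression. Lacour obtains adaptive minimax rates on anisotropic classes, with a penalty containing no mixing term. Akakpo and Lacour (2011), Birgé (2013) and Sart (2014) extend such risk bounds to other classes, losses and chains. This work suggests that dependence costs nothing, but it concerns rates for particular losses. We ask whether the analogy is exact, simultaneously for all decision problems. This is the question of asymptotic equivalence. The closest known results are as follows.

* **Regression.** Equivalence with white noise holds in dimension one (Brown and Low 1996). With Gaussian errors it holds in dimension $D$ for smoothness above $D/2$ (Reiß 2008).
* **Densities.** On $[0,1]$, equivalence holds for Hölder smoothness $\beta>1/2$ (Nussbaum 1996; Brown, Carter, Low and Zhang 2004) and fails at $1/2$ (Brown and Zhang 1998). Jähnisch and Nussbaum (2003) treat independent, non-identically distributed observations on $[0,1]$. Ray and Schmidt-Hieber (2018) find the exact order of the Le Cam distance for $1/2<\beta\le1$. They explain that their coupling becomes infeasible for $\beta>1$, that equivalence in dimension $D$ is expected for $\beta>D/2$, and that this extension "requires different techniques".
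* **Dependent data.** Equivalence is known for structured models. These include autoregression with a known innovation law (Grama and Neumann 2006), continuously observed diffusions (Dalalyan and Reiß 2007), and Gaussian time series (Golubev, Nussbaum and Zhou 2010; Butucea, Meister and Rohde 2024).

To my knowledge, no equivalence theorem was known for a fully nonparametric transition density, and the sharp multivariate density theorem was open. We prove both.

### 1.2 New results

Let $\mathcal X=[0,1]^{d_1}$ and $\mathcal Y=[0,1]^{d_2}$, with $d_1\ge0$, $d_2\ge1$ and $D=d_1+d_2$. Fix $\alpha\in(0,\infty)^D$, $0<a<1/2$ and $L>1$. Let $\Theta$ be the set of functions $\pi$ on $\mathcal X\times\mathcal Y$ such that:

* $\pi\ge2a$, and $\int\pi(x,y)\,dy=1$ for all $x$;
* as a function of its $k$-th coordinate, with the others fixed, $\pi$ has $C^{\alpha_k}$ norm at most $L$.

The $C^\beta$ norm is the sum of the sup norms of the derivatives of order less than $\beta$ and the Hölder constant of the last one. Put
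$$q=\sum_{k=1}^D\frac1{\alpha_k}=\frac D{\bar\alpha},\qquad \rho_n=n^{-\frac{2-q}{2(2+q)}}=n^{-\frac{2\bar\alpha-D}{2(2\bar\alpha+D)}} .$$
Thus $q<2$ means that the harmonic mean $\bar\alpha$ exceeds $D/2$. A *design* is a probability density $w$ on $\mathcal X$ with $a\le w\le2L$. It need not be smooth.

Constants $c,C$ depend only on $d_1,d_2,\alpha,a,L$, and $n$ is large. **We write $A\lesssim B$ for $A\le C(\log n)^CB$.** The Le Cam distance over a parameter set $\Theta'$ is $\Delta(\cdot,\cdot\,;\Theta')$. We consider four experiments.

* $\mathcal M_n$, for $d_1=d_2=d$: observe a Markov chain $X_0,\dots,X_n$ with transition density $\pi$. The initial law is either any fixed law or the stationary density $f_\pi$. Note that $2a\le f_\pi\le L$.
* $\mathcal I_n(w)$: observe $n$ independent pairs with density $w(x)\pi(x,y)$. For $d_1=0$ this is density estimation on $[0,1]^D$.
* $\mathcal W_n(w)$: observe $dY=2\sqrt{w(x)\pi(x,y)}\,dx\,dy+n^{-1/2}dW$.
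* $\mathcal G_n$, for $d_1=d_2$: observe $\Psi_\pi+n^{-1/2}\dot W$ on the disjoint union $\bigsqcup_{k\ge0}\mathcal X^{k+2}$. The real and imaginary parts of $\dot W$ are independent standard white noises, and
$$\Psi_\pi(x_0,\dots,x_k,y)=a\prod_{l=1}^k\sqrt{\pi(x_{l-1},x_l)-a}\;\;e^{\mathrm i\,\Gamma(\pi(x_k,y))},$$
$$\Gamma(p)=\frac1{\sqrt a}\int_{2a}^p\Big(\frac1u-\frac1{4(u-a)}\Big)^{1/2}du .$$

The map $\Psi$ does not depend on $n$, $\alpha$ or $L$. The more obvious drift $2\sqrt{f_\pi\pi}$ would be wrong: on kernels $\pi(x,y)=p(y)$ it carries twice the Fisher information of the chain.

**Theorem A (Markov chains).** If $q<2$, then $\Delta(\mathcal M_n,\mathcal G_n;\Theta)\lesssim\rho_n$.

**Theorem B (densities and conditional densities).** If $q<2$, then $\Delta(\mathcal I_n(w),\mathcal W_n(w);\Theta)\lesssim\rho_n$ for every design $w$.

**Theorem C (dependence costs nothing).** Let $q<2$.

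1. On $\Theta_f=\{\pi\in\Theta:f_\pi=f\}$, the experiments $\mathcal M_n$, $\mathcal I_n(f)$ and $\mathcal W_n(f)$ are at mutual distances $\lesssim\rho_n$.
2. On all of $\Theta$, $\mathcal M_n$ is at distance $\lesssim\rho_n$ from the following experiment. Draw $m=\lfloor an/2\rfloor$ independent pairs with uniform design, and compute the estimator $\hat\pi$ of Lemma 8. Then draw $n-m$ independent pairs with design $(nf_{\hat\pi}-m)/(n-m)$.

**Theorem D (sharpness).** Let $\alpha$ be arbitrary and $\bar\rho_n=\min(1,\rho_n)$. Each of
$$\Delta(\mathcal M_n,\mathcal G_n;\Theta),\qquad\Delta(\mathcal M_n,\mathcal W_n(1);\Theta_1),\qquad\Delta(\mathcal I_n(1),\mathcal W_n(1);\Theta)$$
is at least $c\bar\rho_n/\sqrt{\log(2/\bar\rho_n)}$. Hence these three distances tend to zero **if and only if** $\bar\alpha>D/2$.

In particular, when $\bar\alpha>d$, every procedure for the chain has a counterpart in $\mathcal G_n$ with the same risk up to $o(1)$, and conversely. This holds uniformly over $\Theta$ and over losses with values in $[0,1]$. It therefore applies to tests, confidence sets, and exact minimax constants under bounded losses.

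We assume a compact state space and a positive lower bound on $\pi$, which the risk bounds of Lacour and Sart do not require. Some lower bound is necessary for equivalence even with independent data (Ray and Schmidt-Hieber 2019). Our proof gives the existence of the randomizations between experiments, but not formulas for them.

### 1.3 Method

We replace quantile coupling by differentiation of the Bayes risk along a path of experiments. The path is an Ornstein–Uhlenbeck interpolation of an approximately sufficient statistic, in which each resolution level runs at its own speed. The derivative involves a Stein discrepancy only in the direction of the true parameter. This gives the sharp threshold.

The use of Stein's method along such interpolations is inspired by Ledoux, Nourdin and Peccati (2015) and Bonis (2020). Dependence neighbourhoods go back to Stein (1972). The map $\Psi$ combines regeneration (Nummelin 1978) with a twist in the spirit of Nash (1954). Globalization follows Nussbaum's sample splitting. The lower bound compares Bayes risks on a hypercube, as in Brown and Zhang (1998) and Ray and Schmidt-Hieber (2018).

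## 2. Tools for the Le Cam distance

Let $\mathcal E$ have densities $p_\pi$. For a finitely supported prior $\gamma$, a finite action set and a loss $W$ with values in $[0,1]$, the Bayes risk is
$$r(\mathcal E)=\int\min_\delta\sum_\pi\gamma_\pi W(\pi,\delta)\,p_\pi .$$
Le Cam's randomization theorem (Le Cam 1986, Ch. 2; Torgersen 1991, Ch. 6) states that
$$\Delta(\mathcal E,\mathcal F)=\sup|r(\mathcal E)-r(\mathcal F)|,\tag{1}$$
where the supremum is over all such problems. The bound $|r(\mathcal E)-r(\mathcal F)|\le\Delta$ also holds for general action spaces. We use two further standard facts.

* If two experiments have densities $p_\pi,p'_\pi$ on a common measure space, then $\Delta\le\sup_\pi\|p_\pi-p'_\pi\|_1$.
* Up to equivalence, a Gaussian shift experiment with noise level $n^{-1/2}$ depends only on the mutual distances of its drifts. Moving every drift by at most $\eta$ in $L^2$ changes it by at most $\sqrt n\,\eta$ in $\Delta$.

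**Lemma 1 (interpolation).** Let $\mathcal E_s$, $s\ge0$, have densities $p_{\pi,s}$ on one probability space. Suppose that $s\mapsto p_{\pi,s}$ is continuously differentiable in $L^1$. Suppose also that every $p_{\pi,s}$ is a function of a statistic $S_s$ not depending on $\pi$. If
$$|E[F(S_s)\,\partial_sp_{\pi,s}]|\le\kappa(s)$$
for all $\pi$ and all measurable $|F|\le1$, then $\Delta(\mathcal E_0,\mathcal E_t)\le\int_0^t\kappa(s)\,ds$.

*Proof.* Fix a problem as in (1). The function $r(s)=r(\mathcal E_s)$ is locally Lipschitz. There is a Bayes rule $\delta_s$ for $\mathcal E_s$ that is a function of $S_s$. For every $u$,
$$r(u)\le\sum_\pi\gamma_\pi E[W(\pi,\delta_s)\,p_{\pi,u}],$$
with equality at $u=s$. If $r$ is differentiable at $s>0$, the two sides therefore have the same derivative there. This gives $|r'(s)|\le\kappa(s)$. Integrate and apply (1). ∎

**Lemma 2 (substitution).** Suppose two experiments begin with the same observation $\omega$. Given $\omega$, one continues with an experiment $\mathcal F_\omega$ and the other with $\mathcal F'_\omega$, both having jointly measurable densities. Suppose that $\Delta(\mathcal F_\omega,\mathcal F'_\omega;\Theta_\omega)\le\eta$ for all $\omega$, and that $P_\pi(\pi\notin\Theta_\omega)\le\eta'$ for all $\pi$. Then the two experiments are at distance at most $\eta+\eta'$.

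*Proof.* Each Bayes risk is the expectation of the second-stage Bayes risk under the posterior given $\omega$. Deleting the posterior weights outside $\Theta_\omega$ lowers a second-stage risk by at most their total mass. After this deletion the two risks differ by at most $\eta$. The expected deleted mass is at most $\eta'$. ∎

## 3. Local equivalence

In Sections 3–5 we assume $q<2$. Put
$$K=n^{q/(2+q)},\qquad\varepsilon=K^{-1/q}\log^2n,\qquad\Theta_n(\pi_0)=\{\pi\in\Theta:\|\pi-\pi_0\|_\infty\le\varepsilon\}.$$
Then
$$n\varepsilon^2=K\log^4n,\qquad\sqrt n\,\varepsilon^2\lesssim\rho_n,\qquad\sqrt K\,\varepsilon\lesssim\rho_n.\tag{2}$$

**Proposition 3.** Uniformly in $\pi_0\in\Theta$, the design and the initial law,
$$\Delta(\mathcal I_n(w),\mathcal W_n(w);\Theta_n(\pi_0))\lesssim\rho_n,\qquad\Delta(\mathcal M_n,\mathcal W_n(f_{\pi_0});\Theta_n(\pi_0))\lesssim\rho_n .$$

We treat both cases together. In the independent case, $Z_1,\dots,Z_n$ are the observed pairs. In the Markov case, put $Z_i=(X_{i-1},X_i)$ and $w=f_{\pi_0}$, and assume until §3.5 that $X_0$ has density $w$.

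Let $P^0$ be the law of the data under $\pi_0$. Under $P^0$, each $Z_i$ has law $\mu=w\pi_0\,dx\,dy$, whose density is bounded above and below. For a function $v$ on $\mathcal X\times\mathcal Y$, put
$$v^\circ(x,y)=v(x,y)-\int v(x,y')\pi_0(x,y')\,dy' .$$
Call $v$ *centred* if $v=v^\circ$. In that case the $v(Z_i)$ are martingale differences under $P^0$.

### 3.1 Approximation spaces

Partition the cube into cells whose side in coordinate $k$ is $2^{-\lfloor j/(q\alpha_k)\rfloor}$. There are between $2^{j-D}$ and $2^j$ cells. Let $V_j$ consist of the functions that are, on each cell, polynomials of degree at most $\lceil\max_k\alpha_k\rceil$ in each variable. These spaces are nested.

The Lebesgue orthogonal projection $P_j$ onto $V_j$ is a product of $D$ univariate projections, each bounded in sup norm. Taylor's theorem in each coordinate gives
$$\|u-P_ju\|_\infty\le C2^{-j/q}\tag{3}$$
whenever the coordinatewise $C^{\alpha_k}$ norms of $u$ are at most $C$. This applies to any fixed smooth function of $\pi\in\Theta$.

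Let $H_j=\{v^\circ:v\in V_j\}$, and let $\Pi_j$ be the orthogonal projection onto $H_j$ in $L^2(\mu)$.

**Lemma 4.** (i) Every $L^2(\mu)$-orthonormal system $(\varphi_k)$ in $H_j$ satisfies $\sum_k\varphi_k^2\le C2^j$ pointwise. In particular $\dim H_j\le C2^j$.

(ii) For bounded centred $g$, we have $\|\Pi_jg\|_\infty\le C\|g\|_\infty$.

*Proof.* Subtracting $\int v\,dy$ from $v\in V_j$ keeps $v$ in $V_j$ and leaves $v^\circ$ unchanged. So every element of $H_j$ has the form $v^\circ=v-m(x)$ with $v\in V_j$ and $\int v\,dy=0$. Then
$$\int(v^\circ)^2dy=\int v^2dy+m(x)^2.\tag{4}$$
Equivalence of norms on polynomials gives
$$\|v^\circ\|_\infty^2\le4\|v\|_\infty^2\le C2^j\|v\|_2^2\le C2^j\|v^\circ\|^2_{L^2(\mu)}.$$
Applying this to $\sum_k\varphi_k(z)\varphi_k(\cdot)$ proves (i).

For (ii), write $\Pi_jg=v-m$ as above. The residual $g-v+m$ is centred and orthogonal to $H_j$. It is therefore orthogonal in $L^2(\mu)$ to all functions of $x$ and to $V_j$.

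Let $I\times I'$ be a cell. Testing the residual against $(v-m)1_I(x)$ shows that the average of $(v-m)^2$ over $I\times\mathcal Y$ is at most $C\|g\|_\infty^2$. By (4), so is the average of $m^2$ over $I$. Testing against $v1_{I\times I'}$ bounds the average of $v^2$ over the cell by $C$ times that of $(g+m)^2$, hence by $C\|g\|_\infty^2$. Since $v$ is a polynomial on the cell, $\|v\|_\infty\le C\|g\|_\infty$. ∎

### 3.2 Tilted laws

For $\|h\|_\infty\le1$, let $P^h$ be the probability measure proportional to $\exp(\sum_ih(Z_i))\,P^0$. Write $E^h$ for its expectation.

**Lemma 5.** (i) Under $P^h$, each $Z_i$ has density at most $C$. If $A\in\sigma(Z_l:l\le i)$ and $B\in\sigma(Z_l:l\ge i+k)$, then
$$|P^h(A\cap B)-P^h(A)P^h(B)|\le Ce^{-ck}\min\{P^h(A),P^h(B)\}.$$

(ii) $\|P^h-P^{h'}\|_{TV}\le C\sqrt n\,\|h-h'\|_\infty$.

(iii) On the $\sigma$-field generated by $k$ consecutive $Z_i$, we have $|\log(dP^h/dP^0)|\le Ck\|h\|_\infty$.

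*Proof.* (i) In the independent case the $Z_i$ remain independent and the claim is clear. In the Markov case, $P^h$ has density proportional to $\prod_i\kappa_i(x_{i-1},x_i)$, with $C_1^{-1}\le\kappa_i\le C_1$. Changing one state alters at most two factors, which gives the density bound.

Under this law the process is a Markov chain. Its $i$-th transition density is proportional in $y$ to $\kappa_i(x,y)\beta_i(y)$, where $\beta_i(y)$ is the integral of the later factors. Any two values of $\beta_i$ have ratio at most $C_1^2$. So all transition densities are at least $C_1^{-4}$. The same holds in reversed time. Doeblin's contraction, applied in both directions, gives (i).

(ii) The derivative of $t\mapsto P^{h+t(h'-h)}(A)$ is the covariance of $1_A$ and $\sum_i(h'-h)(Z_i)$. By (i), this sum has variance at most $Cn\|h-h'\|_\infty^2$.

(iii) For a non-null event $A$ in the given $\sigma$-field,
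$$\frac d{dt}\log P^{th}(A)=\sum_l\big(E^{th}[h(Z_l)\mid A]-E^{th}h(Z_l)\big).$$
By (i), the $l$-th term is at most $C\|h\|_\infty$ times a factor decaying exponentially in the distance from $l$ to the $k$ indices. Sum over $l$ and integrate over $t\in[0,1]$. ∎

Fix $b=\lceil C\log n\rceil$ so that the coefficient $Ce^{-cb}$ in (i) is at most $n^{-3}$.

### 3.3 Approximate Gaussian integration by parts

**Lemma 6.** Let $v$ be a bounded centred function. Let $\psi$ be a centred vector-valued function with $(2b+1)\sup|\psi|\le1$. Put
$$T=\sum_i\psi(Z_i),\qquad\Sigma=n\int\psi\psi^\top d\mu,\qquad\mathbf m=n\int v\psi\,d\mu .$$
Let the data have law $P^h$ with $\|h\|_\infty\le C\varepsilon$. Put $G_i=v(Z_i)-E^hv(Z_i)$, and let $\zeta$ be an independent standard Gaussian vector. Then, for every measurable $|F|\le1$,
$$\Big|E\Big[F(T+\zeta)\Big(\sum_iG_i-\mathbf m\cdot\zeta\Big)\Big]\Big|\lesssim\|v\|_\infty\Big(\sqrt n\sup|\psi|+\|\Sigma\|_{HS}+\sqrt n\,\varepsilon\|\Sigma\|_{op}^{1/2}+\frac1n\Big).$$
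The constants do not depend on the dimension of $\psi$.

*Proof.* We may assume $\|v\|_\infty=1$. Let $U_i=\sum_{|l-i|\le b}\psi(Z_l)$, so that $|U_i|\le\delta:=(2b+1)\sup|\psi|\le1$.

By Lemma 5(i), the joint law of $(Z_l)_{l<i-b}$, $Z_i$ and $(Z_l)_{l>i+b}$ is within $Cn^{-3}$ in total variation of the product of its three marginals. Hence
$$E[G_iF(T-U_i+\zeta)]=O(n^{-3}).$$
Put $e(u)=1-\exp(-u\cdot\zeta-|u|^2/2)$. Translating $\zeta$, conditionally on the data, shows that the left side equals $E[G_iF(T+\zeta)(1-e(U_i))]$. Up to $O(n^{-2})$, the quantity to be bounded is therefore
$$\big|E[F(T+\zeta)(R_1+R_2+R_3)]\big|\le\|R_1\|_2+\|R_2\|_2+\|R_3\|_2,$$
where
$$R_1=\sum_i\big(G_ie(U_i)-E[G_ie(U_i)\mid\zeta]\big),$$
$$R_2=\sum_iE[G_i(e(U_i)-U_i\cdot\zeta)\mid\zeta],\qquad R_3=\Big(\sum_iE[G_iU_i]-\mathbf m\Big)\cdot\zeta .$$
We use the Gaussian identities
$$E_\zeta[e(u)e(u')]=e^{u\cdot u'}-1,$$
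$$E_\zeta[(e(u)-u\cdot\zeta)(e(u')-u'\cdot\zeta)]=e^{u\cdot u'}-1-u\cdot u'.$$

*The term $R_1$.* View $G_ie(U_i)$ as a random element of the Hilbert space of square-integrable functions of $\zeta$. Its norm is at most $C\delta$, and it depends only on the $Z_l$ with $|l-i|\le b$. Terms more than $3b$ apart thus have covariance $O(\delta^2n^{-3})$. Hence $\|R_1\|_2^2\le Cnb\delta^2$.

*The term $R_2$.* Let primes denote an independent copy of the data. The squared norm of the $i$-th summand is
$$E\big[G_iG_i'(e^{U_i\cdot U_i'}-1-U_i\cdot U_i')\big]\le4E(U_i\cdot U_i')^2 .$$
By Cauchy–Schwarz and the density bound in Lemma 5(i), this is at most
$$Cb^4\iint(\psi(z)\cdot\psi(z'))^2\,d\mu(z)\,d\mu(z')=Cb^4n^{-2}\|\Sigma\|_{HS}^2 .$$
The triangle inequality gives $\|R_2\|_2\le Cb^2\|\Sigma\|_{HS}$.

*The term $R_3$.* The martingale property gives $E^0U_i=0$ and $E^0[G_iU_i]=\mathbf m/n$. For a unit vector $u$, Lemma 5(iii) gives
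$$|(E^h-E^0)[G_i\,u\cdot U_i]|\le Cb\varepsilon\,E^0|u\cdot U_i|\le Cb^2\varepsilon\,(\|\Sigma\|_{op}/n)^{1/2}.$$
Hence $\|R_3\|_2\le Cb^2\sqrt n\,\varepsilon\|\Sigma\|_{op}^{1/2}$. ∎

### 3.4 The path of experiments

Let $j_0=\lceil\log_2K\rceil$ and $J=2j_0$. Put $\lambda_j=2^{(j-j_0)/2}$ for $j_0\le j\le J$. *Level $j_0$* is the space $H_{j_0}$, and *level $j>j_0$* is $H_j\ominus H_{j-1}$. Let the vector $\Phi$ list an orthonormal basis of each level, and put
$$S=n^{-1/2}\sum_i\Phi(Z_i).$$

For $\pi\in\Theta_n(\pi_0)$, put $\ell=\log(\pi/\pi_0)$ and $g=\ell^\circ$. The law of the data under $\pi$ is $P^\ell$. We have $\ell=(\pi-\pi_0)/\pi_0+O(\varepsilon^2)$, and the first term is centred. So $\|\ell-g\|_\infty\le C\varepsilon^2$. By (3) and Lemma 4(ii), $\|g-\Pi_jg\|_\infty\le C2^{-j/q}$. In particular,
$$\|\ell-\Pi_Jg\|_\infty\le C\varepsilon^2.\tag{5}$$

Let $g_j$ be the projection of $g$ on level $j$. The preceding bounds, together with $\|g_{j_0}\|_\infty\le C\|g\|_\infty$, give $\|g_j\|_\infty\le C\varepsilon\lambda_j^{-2/q}$. Since $q<2$,
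$$\sum_j\lambda_j\|g_j\|_\infty\le C\varepsilon.\tag{6}$$
Define $\theta=\theta(\pi)$ by $\Pi_Jg=n^{-1/2}\theta\cdot\Phi$.

For $s\ge0$, put
$$u_j(s)=\varepsilon^2\lambda_j^2+s\lambda_j .$$
Let $A_s$ be the diagonal matrix equal to $e^{-u_j(s)}$ on level $j$. Put $B_s=(I-A_s^2)^{1/2}$ and $M_s=B_s^{-1}A_s$. Take data with law $P^0$ and an independent standard Gaussian vector $\xi$. Define $\mathcal E_s$ by
$$S_s=A_sS+B_s\xi,\qquad p_{\pi,s}=\frac{e^{\theta\cdot S_s}}{Ee^{\theta\cdot S_s}} .$$
Since $S$ is bounded and $u_j>0$, these densities are continuously differentiable in $L^1$.

Under $p_{\pi,s}$, the data have law $P^{h_s}$, where
$$h_s=\sum_je^{-u_j(s)}g_j,\qquad\|h_s\|_\infty\le C\varepsilon .$$
Moreover, $\zeta=\xi-B_s\theta$ is then standard Gaussian and independent of the data.

**The start of the path.** Using (6) and $1-e^{-x^2}\le x$ for $x\ge0$,
$$\|\Pi_Jg-h_0\|_\infty\le\varepsilon\sum_j\lambda_j\|g_j\|_\infty\le C\varepsilon^2,\qquad|B_0\theta|^2\le2n\varepsilon^2\sum_j\lambda_j^2\|g_j\|_\infty^2\le Cn\varepsilon^4 .$$
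By (5) and Lemma 5(ii), the law with density $p_{\pi,0}$ is within $C\sqrt n\,\varepsilon^2$ in total variation of $P^\ell\otimes N(0,I)$. So $\mathcal E_0$ is within $C\sqrt n\,\varepsilon^2$ of the original experiment.

**The end of the path.** As $s\to\infty$, $p_{\pi,s}\to\exp(\theta\cdot\xi-|\theta|^2/2)$ in $L^1$. The Bayes risks in (1) therefore converge to those of $\mathcal E_\infty=\{N(\theta,I)\}$. This experiment is equivalent to white noise of level $n^{-1/2}$ with drift $\sqrt{w\pi_0}\,\Pi_Jg$. By (5),
$$2\sqrt{w\pi}-2\sqrt{w\pi_0}=2\sqrt{w\pi_0}\,(e^{\ell/2}-1)=\sqrt{w\pi_0}\,\Pi_Jg+O(\varepsilon^2).$$
So $\mathcal E_\infty$ is within $C\sqrt n\,\varepsilon^2$ of $\mathcal W_n(w)$.

**The speed of the path.** Fix $s$ and $\pi$, and let dots denote derivatives in $s$. We apply Lemma 6 with
$$h=h_s,\qquad v=\dot h_s=n^{-1/2}(\dot A_s\theta)\cdot\Phi,\qquad\psi=n^{-1/2}M_s\Phi .$$
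Then $T=M_sS$, $\Sigma=M_s^2$ and $\mathbf m=M_s\dot A_s\theta=-\dot B_s\theta$. The score $\partial_s\log p_{\pi,s}$ equals $\theta\cdot(\dot A_sS+\dot B_s\xi)$ minus its mean under $p_{\pi,s}$. That is,
$$\partial_s\log p_{\pi,s}=\sum_iG_i-\mathbf m\cdot\zeta .$$
Also, $S_s=B_s(T+\zeta)+B_s^2\theta$ is a function of $T+\zeta$. Thus Lemma 6 bounds exactly the quantity required in Lemma 1.

On level $j$, the matrix $M_s^2$ equals
$$m_j^2=(e^{2u_j}-1)^{-1}\le\min(u_j^{-1},u_j^{-2}).$$
Since $2^j\le2K\lambda_j^2$, Lemma 4(i) gives
$$n\sup|\psi|^2\le CK\sum_j\lambda_j^2m_j^2,\qquad\|\Sigma\|_{HS}^2\le CK\sum_j\lambda_j^2m_j^4 .$$
First, $u_j\ge\varepsilon^2\lambda_j^2$. Hence $(2b+1)^2\sup|\psi|^2\le Cb^2JK/(n\varepsilon^2)\le C/\log n$, and the hypothesis of Lemma 6 holds. Second, $u_j\ge\lambda_j(s+\varepsilon^2)$. Hence
$$n\sup|\psi|^2+\|\Sigma\|_{HS}^2\le\frac{CJK}{(s+\varepsilon^2)^2},\qquad\|\Sigma\|_{op}^{1/2}\le\frac1{s+\varepsilon^2}.$$
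Finally, (6) gives $\|v\|_\infty\le C\varepsilon e^{-s}$. By Lemmas 1 and 6 and by (2),
$$\Delta(\mathcal E_0,\mathcal E_\infty)\lesssim\int_0^\infty\varepsilon e^{-s}\Big(\frac{\sqrt K}{s+\varepsilon^2}+\frac1n\Big)ds\lesssim\rho_n .$$
This proves Proposition 3, apart from the choice of initial law.

### 3.5 The initial law

Run two $\pi_0$-chains from any two fixed initial laws. At each step, with probability $2a$, send both to the same uniform point. Otherwise use the residual kernel $(\pi_0-2a)/(1-2a)$. After the first common jump, at a geometric time $\tau$, move them together.

The likelihood ratios $\prod_i(\pi/\pi_0)(Z_i)$ of the two chains share all factors after $\tau$, and the product of those factors has conditional mean one. Their $L^1$ distance is therefore at most $2E(e^{C\varepsilon\tau}-1)\le C\varepsilon$.

For the stationary start, write $f=f_\pi$ and $f_0=f_{\pi_0}$. In operator notation, $f-f_0=f(\pi-\pi_0)+(f-f_0)\pi_0$. Doeblin's contraction gives $\|f-f_0\|_1\le\|\pi-\pi_0\|_\infty/(2a)$. The same identity then gives
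$$\|f_\pi-f_{\pi_0}\|_\infty\le C\|\pi-\pi_0\|_\infty.\tag{7}$$
Thus, on a sup-norm ball of any sufficiently small radius $\varepsilon$, changing the initial law costs at most $C\varepsilon$. Proposition 3 follows. ∎

## 4. The variance-stabilizing map

**Proposition 7.** Uniformly in $\pi_0\in\Theta$, we have $\Delta(\mathcal G_n,\mathcal W_n(f_{\pi_0});\Theta_n(\pi_0))\le C\sqrt n\,\varepsilon^2$.

*Proof.* Let $u$ be bounded with $\int u(x,y)\,dy=0$. We first prove the exact identity
$$\|d\Psi_\pi(u)\|_2^2=\iint f_\pi(x)\frac{u(x,y)^2}{\pi(x,y)}\,dx\,dy.\tag{8}$$
Put $e_0=1$ and $e_k(y)=\int e_{k-1}(x)(\pi(x,y)-a)\,dx$, so that $\int e_k=(1-a)^k$. Iterating the equation $f_\pi(y)=a+\int f_\pi(x)(\pi(x,y)-a)\,dx$ gives $f_\pi=a\sum_{k\ge0}e_k$. On $\mathcal X^{k+2}$,
$$d\Psi_\pi(u)=\Psi_\pi\Big(\frac12\sum_{l=1}^k\frac u{\pi-a}(x_{l-1},x_l)+\mathrm i\,\big(\Gamma'(\pi)u\big)(x_k,y)\Big).$$
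The imaginary part of the bracket contributes to the squared norm
$$a^2\sum_k\iint e_k\,\Gamma'(\pi)^2u^2=\iint f_\pi u^2\Big(\frac1\pi-\frac1{4(\pi-a)}\Big).$$
In the square of the real part, the cross terms vanish. To see this, integrate the variables from last to first, using $\int(\pi-a)\,dy=1-a$ and $\int u\,dy=0$. The diagonal terms contribute
$$\frac{a^2}4\sum_{l\ge1}\sum_{k\ge l}(1-a)^{k-l}\iint\frac{e_{l-1}u^2}{\pi-a}=\iint\frac{f_\pi u^2}{4(\pi-a)} .$$
Adding the two contributions proves (8).

Now take $u=\pi-\pi_0$ and $\pi_t=\pi_0+tu\in\Theta$ for $0\le t\le1$. On $\mathcal X^{k+2}$ we have
$$|\partial_t^2\Psi_{\pi_t}|\le C(k+1)^2\varepsilon^2|\Psi_{\pi_t}|,\qquad\int_{\mathcal X^{k+2}}|\Psi_{\pi_t}|^2=a^2(1-a)^k.$$
Hence $\|\Psi_\pi-\Psi_{\pi_0}-d\Psi_{\pi_0}(u)\|_2\le C\varepsilon^2$. Similarly,
$$2\sqrt{f_{\pi_0}\pi}-2\sqrt{f_{\pi_0}\pi_0}=u\sqrt{f_{\pi_0}/\pi_0}+O(\varepsilon^2).$$
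By (8), the two linearized families of drifts have the same mutual distances. ∎

## 5. Global equivalence

**Lemma 8.** Let $\Theta'\subset\Theta$ and $an/4\le m\le n$. In each of $\mathcal M_m$, $\mathcal I_m(w)$, $\mathcal W_m(w)$ and $\mathcal G_m$ there is an estimator $\hat\pi$, taking finitely many values in $\Theta'$, such that
$$\sup_{\pi\in\Theta'}P_\pi(\|\hat\pi-\pi\|_\infty>\varepsilon)\le1/n .$$

*Proof.* By equicontinuity, $\Theta'$ has a finite $K^{-1/q}$-net in sup norm. It suffices to find any estimator with error $O(K^{-1/q}\log n)$, with the stated probability, and to round it to the net. Recall that $K^{-1/q}=\sqrt{K/n}$.

*Pairs and chains.* For the chain, keep every $\lceil C\log n\rceil$-th pair. By Doeblin's condition, the retained pairs are within $n^{-2}$ in total variation of independent pairs with design $f_\pi$. So in both cases we may use $N\ge cn/\log n$ independent pairs $(x_i,y_i)$ with a possibly unknown design $w$.

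We use Lacour's least-squares estimator on $V_{j_0}$. On a cell, let $(\varphi_k)$ be a Lebesgue-orthonormal polynomial basis. It has bounded size, and $|\varphi_k|\le C\sqrt K$. The coefficient vector of the estimator is $\hat G^{-1}\hat c$, where
$$\hat c_k=\frac1N\sum_i\varphi_k(x_i,y_i),\qquad\hat G_{kl}=\frac1N\sum_i\int(\varphi_k\varphi_l)(x_i,y)\,dy .$$
Set it to zero if $\hat G$ is singular. The means $\bar c$ and $\bar G$ satisfy $|\bar c|\le CK^{-1/2}$ and $\bar G\succeq aI$.

The summands of $\hat c$ are bounded by $C\sqrt K$ and have variance at most $C$. Those of $\hat G$ are bounded by $CK$ and have variance at most $CK$. By Bernstein's inequality, with probability at least $1-n^{-2}$, on all cells,
$$|\hat c-\bar c|\le\frac{C\log n}{\sqrt n},\qquad\|\hat G-\bar G\|\le\frac{C\sqrt K\log n}{\sqrt n}=o(1).$$
Then $|\hat G^{-1}\hat c-\bar G^{-1}\bar c|\le Cn^{-1/2}\log n$, which contributes a sup-norm error of at most $CK^{-1/q}\log n$. The vector $\bar G^{-1}\bar c$ represents the $w$-weighted projection of $\pi$ on the cell. This projection is bounded in sup norm and reproduces polynomials. By (3), its error is at most $CK^{-1/q}$.

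*Gaussian experiments.* In $\mathcal W_m(w)$, divide the observation by $2\sqrt w$. In $\mathcal G_m$, take the component $k=0$ and divide by $a$. Then apply $P_{j_0}$. By (3) and Gaussian tail bounds, we estimate $\sqrt\pi$, respectively $e^{\mathrm i\Gamma(\pi)}$, with sup-norm error $O(K^{-1/q}\sqrt{\log n})$. Choose the net point whose transform is closest to this estimate.

It remains to invert the second transform. Suppose $\|e^{\mathrm i\Gamma(\pi)}-e^{\mathrm i\Gamma(\pi')}\|_\infty\le\eta<1/2$. The continuous function $\Gamma(\pi)-\Gamma(\pi')$ vanishes somewhere, because $\int(\pi-\pi')\,dy=0$. It never equals $\pm1$. Since the cube is connected, it stays in $(-1,1)$, and it is therefore bounded by $2\eta$. As $\Gamma'\ge c$ on $[2a,L]$, we get $\|\pi-\pi'\|_\infty\le C\eta$. ∎

For $an/4\le m\le n$ we have $\rho_m\le C\rho_n$ and $\Theta_n(\pi_0)\subset\Theta_m(\pi_0)$. Thus Propositions 3 and 7 apply to all the subsamples below.

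**Proof of Theorem A.** Write $n=n_1+n_2$ with $n_1=\lfloor n/2\rfloor$. Compute $\hat\pi$ from the first $n_1$ transitions. Given those transitions, the rest of the path is $\mathcal M_{n_2}$ started at $X_{n_1}$. By Propositions 3 and 7, it is at distance $\lesssim\rho_n$ from $\mathcal G_{n_2}$ on $\Theta_n(\hat\pi)$. Lemma 2 gives
$$\Delta(\mathcal M_n,\mathcal M_{n_1}\otimes\mathcal G_{n_2};\Theta)\lesssim\rho_n .$$
In the product experiment, observe $\mathcal G_{n_2}$ first and compute an estimator from it. The same argument replaces $\mathcal M_{n_1}$ by $\mathcal G_{n_1}$. Finally, $\mathcal G_{n_1}\otimes\mathcal G_{n_2}$ is equivalent to $\mathcal G_n$. ∎

**Proof of Theorems B and C(1).** Repeat the same two substitutions with $\mathcal W(w)$ or $\mathcal W(f)$ in place of $\mathcal G$, using Proposition 3. For C(1), take $\Theta'=\Theta_f$ in Lemma 8, so that $f_{\hat\pi}=f$. ∎

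**Proof of Theorem C(2).** Let $\mathcal W[v]$ denote white noise of unit level with drift $2\sqrt{v(x)\pi(x,y)}$. Comparing distances between drifts shows that $\mathcal W[v]\otimes\mathcal W[v']$ is equivalent to $\mathcal W[v+v']$. Each substitution below costs $\lesssim\rho_n$ by Lemma 2.

Put $\hat f=f_{\hat\pi}$. Then $(n\hat f-m)/(n-m)$ is a design. By Proposition 3, replace the second batch by $\mathcal W[n\hat f-m]$. By Proposition 7, replace that by $\mathcal G_{n/2}\otimes\mathcal W[n\hat f/2-m]$.

Compute $\tilde\pi$ from $\mathcal G_{n/2}$, and put $\tilde f=f_{\tilde\pi}$. If $\Theta_n(\hat\pi)\cap\Theta_n(\tilde\pi)$ is nonempty, (7) gives $\|\hat f-\tilde f\|_\infty\le C\varepsilon$. Both $n\hat f/2-m$ and $n\tilde f/2-m$ are at least $an/2$. On this intersection, the drifts $2\sqrt v(\sqrt\pi-\sqrt{\tilde\pi})$ for these two choices of $v$ therefore differ by $O(\sqrt n\,\varepsilon^2)$. So we may replace $\hat f$ by $\tilde f$.

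Now condition on $\mathcal G_{n/2}$ and replace the first batch by $\mathcal W[m]$. What remains besides $\mathcal G_{n/2}$ is $\mathcal W[n\tilde f/2]$, which Proposition 7 replaces by a second copy of $\mathcal G_{n/2}$. We have reached $\mathcal G_n$, and Theorem A completes the proof. ∎

## 6. Proof of Theorem D

We construct a submodel on which the Gaussian experiments have an exact symmetry. We then measure how far the original experiment is from having it.

### Step 1: a hypercube

Choose $\phi\in C_c^\infty(0,1)$ with $\int\phi=0$, $\int\phi^2=1$ and $\int\phi^3\ne0$. Put $\chi=\phi^{\otimes D}$ and $\kappa=\int\chi^3\ne0$. Let $q'=\min(q,2)$, fix a small $c_0>0$, and define $t$ by
$$nt^2(t/c_0)^{q'}=1 .$$
Take $N\asymp t^{-q'}$ disjoint boxes $Q_1,\dots,Q_N$ with side $(t/c_0)^{q'/(q\alpha_l)}$ in coordinate $l$. In the Markov case, place them inside the set where the first coordinate of $x$ is below $1/2$ and that of $y$ is above $1/2$. Then
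$$n|Q_k|=t^{-2},\qquad t\sqrt N\asymp\bar\rho_n .$$
Let $\chi_k$ be $\chi$ transported affinely to $Q_k$, and put
$$\pi_\omega=1+t\sum_k\omega_k\chi_k,\qquad\omega\in\{0,1\}^N.$$
The perturbation has coordinatewise Hölder norms at most $Cc_0$, so $\pi_\omega\in\Theta$. In the Markov case $\int\chi_k\,dx=0$, so $f_{\pi_\omega}=1$. We take $X_0$ uniform. By §3.5, another initial law changes the distances by $O(t)$, which is negligible compared with the claimed bound.

Let $\mathcal E$ be $\mathcal M_n$ or $\mathcal I_n(1)$ restricted to this family. Let $\mathcal E'$ be the same experiment with $\omega$ relabelled as $1-\omega$.

Call the *record* the list of which $Z_i$ fall in which boxes. Under Lebesgue measure, given the record, the $Z_i$ that fall in boxes are independent and uniform on their boxes. This is clear for independent pairs. For the chain, if $Z_i$ is in a box, then $Z_{i-1}$ and $Z_{i+1}$ automatically are not. So the pairs in boxes involve disjoint states, and the remaining constraints of the record do not involve those states.

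Each likelihood factor $1+t\omega_k\chi_k$ has average one on its box. Hence the law of the record does not depend on $\omega$. Given the record, box $k$ supplies $n_k$ independent observations from $1+t\omega_k\chi$, after rescaling. Moreover,
$$En_k=t^{-2},\qquad\operatorname{Var}n_k\le t^{-2},\tag{9}$$
because the indicators $1\{Z_i\in Q_k\}$ have nonpositive covariances.

### Step 2: the Gaussian experiments are invariant under $\omega\mapsto1-\omega$

For $\mathcal W_n(1)$, distances between drifts depend only on Hamming distance.

For $\mathcal G_n$, consider $\operatorname{Re}\int\Psi_{\pi_\omega}\overline{\Psi_{\pi_{\omega'}}}$ over one component of the disjoint union. The integrand is $a^2$ times a product over consecutive pairs of coordinates. The last factor is $\cos(\Gamma(\pi_\omega)-\Gamma(\pi_{\omega'}))$, and the others are $\sqrt{(\pi_\omega-a)(\pi_{\omega'}-a)}$.

Given the record of these pairs, the average of the integrand factors into constants and box averages. On a box where $\omega$ and $\omega'$ agree, the two kinds of average are $1$ and $1-a$, whatever the common value. On a box where they differ, the averages are symmetric in $\omega$ and $\omega'$. So the Gram matrix of the drifts is invariant.

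By the triangle inequality, each distance in Theorem D is at least $\Delta(\mathcal E,\mathcal E')/2$.

### Step 3: a difference of Bayes risks

Let $\sigma(x)=1/(1+e^{-x})$. Give the $\omega_k$ independent Bernoulli priors with mean $\sigma(\beta)$, and use the loss $T=\sum_k(\delta_k-\omega_k)^2$ for $\delta\in[0,1]^N$. The likelihood factors over $k$, so the posterior is a product measure.

Let $\Lambda$ be the log-likelihood ratio for $\omega_k$. The posterior mean of $\omega_k$ is $\sigma(\beta+\Lambda)$. The Bayes risk of this coordinate is therefore
$$(1-\sigma(\beta))\,E[\sigma(\beta+\Lambda)\mid\omega_k=0].$$
Given $n_k$ and $\omega_k=0$, $\Lambda$ is a sum of $n_k$ independent copies of a variable bounded by $Ct$. In $\mathcal E$ this variable is $\log(1+t\chi)$ under the uniform law. In $\mathcal E'$ it is $-\log(1+t\chi)$ under the density $1+t\chi$. By Taylor expansion, its first three cumulants satisfy
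$$t^{-2}(c_1,c_2,c_3)=O(t^2)+\begin{cases}(-\frac12+\frac{\kappa t}3,\;1-\kappa t,\;\kappa t)&\text{in }\mathcal E,\\[2pt](-\frac12+\frac{\kappa t}6,\;1,\;-\kappa t)&\text{in }\mathcal E'.\end{cases}\tag{10}$$

All derivatives of $\sigma$ are bounded. Replace the summands one at a time by Gaussians with the same mean and variance. Each replacement contributes $c_3/6$ times an expectation of $\sigma'''$, plus $O(t^4)$. The same replacement argument shows that this expectation is within $O(n_kt^3+t^2)$ of its fully Gaussian value. Thus, given $n_k$, with $\Lambda_G\sim N(n_kc_1,n_kc_2)$,
$$E\sigma(\beta+\Lambda)=E\sigma(\beta+\Lambda_G)+\frac{n_kc_3}6E\sigma'''(\beta+\Lambda_G)+O(n_kt^4+n_k^2t^6).$$
By the heat equation, both Gaussian expectations are functions of $n_kt^2$ with bounded first and second derivatives. By (9), $n_kt^2$ has mean one and variance at most $t^2$. After averaging over $n_k$, we may therefore replace $n_k$ by $t^{-2}$, with a total error $O(t^2)$.

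Let $R$ and $R'$ be the Bayes risks for $T$ in $\mathcal E$ and $\mathcal E'$, and let $\Lambda_*\sim N(-\frac12,1)$. From (10),
$$\frac{R-R'}N=(1-\sigma(\beta))\,\kappa t\;E\Big[\Big(\frac{\sigma'}6-\frac{\sigma''}2+\frac{\sigma'''}3\Big)(\beta+\Lambda_*)\Big]+O(t^2).$$
The expectation has integral $1/6$ over $\beta\in\mathbb R$. Fix a $\beta$ at which it is nonzero. Then
$$|R-R'|\asymp Nt\asymp\bar\rho_n\sqrt N.\tag{11}$$

### Step 4: a bounded loss

In either experiment, let $V$ be the sum of the posterior variances. For any decision rule, put
$$T^*=T-E[T\mid\text{data}]+V,$$
where any randomization is counted as part of the data. Then $T\ge T^*$, with equality for the posterior mean. Also $ET^*=EV$, which is $R$ or $R'$. Write
$$T^*-EV=(T-E[T\mid\text{data}])+(V-E[V\mid\text{record}])+(E[V\mid\text{record}]-EV).$$
Each of the first two terms is conditionally a centred sum of $N$ independent bounded variables.

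The law of the record is that generated by at most $n+1$ independent uniform variables. Changing one of these changes at most four counts, each by at most two. Changing a count by one changes $E[V\mid\text{record}]$ by $O(t^2)$, since $c_1,c_2=O(t^2)$. Finally, $nt^4\le CN$. The inequalities of Hoeffding and McDiarmid now give
$$P(|T^*-EV|>u\sqrt N)\le Ce^{-cu^2}.\tag{12}$$

Consider the loss $(T-R)/(u\sqrt N)$, clipped to $[-1,1]$. It is nondecreasing in $T$. For $u$ larger than a constant, (11) gives $|R-R'|\le u\sqrt N/2$. By (12) and the properties of $T^*$, its Bayes risk is
$$O(e^{-cu^2})\ \text{ in }\mathcal E,\qquad\frac{R'-R}{u\sqrt N}+O(e^{-cu^2})\ \text{ in }\mathcal E'.$$
Therefore
$$2\Delta(\mathcal E,\mathcal E')\ge\frac{c\bar\rho_n}u-Ce^{-cu^2}.$$
Taking $u$ to be a sufficiently large multiple of $\sqrt{\log(2/\bar\rho_n)}$ proves Theorem D. ∎
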